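\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\Leb{\operatorname{Leb}}
\def\dv{\operatorname{div}}
\def\id{\operatorname{id}}

\title{Rigidity of joinings for horocycle flows of smooth $\mathrm{SL}(2,\R)$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Ratner's isomorphism and joinings theorems for smooth actions of $\mathrm{SL}(2,\R)$ that need not be homogeneous. Consider the suspension of any ergodic area preserving action of a cocompact lattice on a closed surface. We show that every ergodic joining of its horocycle flow with the horocycle flow of any other action is a translate of an $\mathrm{SL}(2,\R)$-invariant joining. The same holds for fibres of any dimension if the derivative cocycle is irreducible with a simple top exponent. We also show that for smooth actions on closed manifolds having no invariant subbundle with only zero exponents, the horocycle flow determines the action up to measurable isomorphism.
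\end{abstract}
\tableofcontents

\section{Introduction}

Let $G=\mathrm{SL}(2,\R)$ and
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
Every probability preserving action of $G$ contains a \emph{horocycle flow}, the action of $U=\{u_s\}$. This paper is about joinings of such flows. Ratner \cite{R82,R83} discovered that on the spaces $G/\Gamma$ the flow remembers the whole action: up to a time shift, isomorphisms and ergodic joinings of the flows are isomorphisms and joinings of the $G$-actions. Witte \cite{W} and Ratner \cite{R91} carried this rigidity over to all homogeneous spaces. Some hypothesis on the action is needed. For instance, the Gaussian actions of different complementary series are not isomorphic, while their horocycle flows are. Our goal is to show that, for large classes of actions, smoothness can replace homogeneity.

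Ratner's theory has been extended to time changes \cite{R86,R87,T,AFR,LW,NW} and to variable curvature \cite{FO}. Dong, Kanigowski and Wei \cite{DKW} isolated its mechanism in two abstract properties, the strong R-property and the $C(q)$-property. In the examples behind all these works, nearby orbits separate at a controlled speed along a flow that commutes with the given one, or with the flow being reparametrized. A general smooth action offers nothing of the kind. The direction of divergence is only measurable, it is not tangent to a centralizer, and the speed fluctuates with the Lyapunov cocycle of $a_t$. For such actions there are deep results on measures invariant under both $u_s$ and $a_t$, and on stationary measures \cite{EM,BR,BEFR}. For $U$ alone, unique ergodicity is known on flat projective bundles with irreducible monodromy and simple top exponent \cite{BEW}, and a drift argument on strata of translation surfaces has just been announced in \cite{F}.

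Our results are as follows. The terminology is explained in Section \ref{sec:def}.

\begin{theorem}\label{thm:main}
Let a cocompact lattice $\Gamma<G$ act smoothly on a closed manifold $N$ of positive dimension, preserving an ergodic volume, and let $X=(G\times N)/\Gamma\to G/\Gamma$ be the suspension. Assume that $N$ is a surface or, more generally, that the vertical bundle is neutral or proximal irreducible. Let $Y$ be any ergodic $G$-space and $\rho$ an ergodic joining of the horocycle flows on $X$ and $Y$.
\begin{enumerate}
\item The limit $\rho_\infty=\lim_{t\to+\infty}a_{-t}\rho$ exists and is an ergodic $G$-invariant joining.
\item If $X$ is not exceptional, then $(u_c\times\id)\rho=\rho_\infty$ for some $c\in\R$. If $X$ is exceptional, then some $(u_c\times\id)\rho$ is a slide of $\rho_\infty$. When $N$ is a surface, $X$ can be exceptional only if the vertical exponents equal $\pm\frac12$.
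\item If $\rho_\infty$ is the product measure, so is $\rho$. Hence the horocycle flows are disjoint if and only if the $G$-actions are disjoint.
\item If $Y$ is also a suspension as above and the horocycle flows are isomorphic, then the $G$-actions are isomorphic.
\end{enumerate}
\end{theorem}

A surface group maps onto a free group, so any two area preserving surface diffeomorphisms that generate an ergodic group give an example. Slides are the counterpart of translations by the centralizer, and they already occur in homogeneous examples. For isomorphisms we need neither a volume, nor a fibration, nor irreducibility.

\begin{theorem}\label{thm:iso}
Let $G$ act smoothly on a closed manifold $X$, preserving an ergodic probability measure for which $TX$ has no nonzero neutral subbundle. Let $Y$ be any ergodic $G$-space and $\psi:Y\to X$ a factor map of the horocycle flows. Then $a_{-t}\psi a_t$ converges in measure, as $t\to+\infty$, to a factor map of the $G$-actions. If $Y$ satisfies the same assumptions as $X$ and $\psi$ is invertible, the limit is an isomorphism.
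\end{theorem}

The main step towards Theorem \ref{thm:main} is a disjointness criterion, Theorem \ref{thm:dis}, in which the second system is an arbitrary ergodic flow. Its proof adapts the exponential drift of Benoist and Quint \cite{BQ}, with leafwise measures as in \cite{EM,BR}, to measures that are not $a_t$-invariant. We use only those times at which the derivative along the direction of divergence is bounded; a related recurrence device appears in \cite{F}. An entropy count shows that there are enough such times. As in \cite{R83,DKW}, one then needs ergodicity in the direction of divergence. We obtain it by compensated compactness.

We do not classify all $U$-invariant measures, and we do not treat joinings for general reducible cocycles. See the questions at the end of the paper.

\section{Definitions}\label{sec:def}

Smooth means $C^\infty$. Logarithms are in base $2$, and $a:=a_{\ln2}$. Thus $au_sa^{-1}=u_{2s}$ and $av_ra^{-1}=v_{r/2}$.

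\subsection{Joinings}

A \emph{$G$-space} is a standard probability space $(Y,\nu)$ with a measure preserving action of $G$. We may assume that $Y$ is compact metric and the action is continuous. By Moore's theorem \cite{M}, a function on $Y$ that is invariant under $U$, or under $a$, is $G$-invariant. In particular the $U$-ergodic components of a $G$-invariant measure are $G$-invariant.

A \emph{joining} of two actions on $(X,\mu)$ and $(Y,\nu)$ is an invariant measure $\rho=\int\rho_y\otimes\delta_y\,d\nu(y)$ on $X\times Y$ with marginals $\mu$ and $\nu$. The actions are \emph{disjoint} if $\mu\otimes\nu$ is the only joining. We call $\rho$ \emph{finite over $Y$} if almost every $\rho_y$ is finitely supported.

If $B$ is a common factor, $\rho$ is a joining \emph{over $B$} if $x$ and $y$ have the same image in $B$ almost surely. If $B$ is a factor of $X$ only, any joining becomes a joining over $B$ once $Y$ is replaced by $B\times Y$ with the projected measure.

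\subsection{$G$-bundles}

A \emph{$G$-bundle} is an equivariant submersion $\pi:X\to B$ of closed manifolds with smooth $G$-actions, together with an ergodic $G$-invariant probability measure $\mu$ on $X$. The base may be a point. We write $E=\ker D\pi$ for the \emph{vertical bundle}, $d$ for a Riemannian distance on $X$, and $\exp$ for the exponential map of the fibres. A \emph{pair} always consists of two points in the same fibre.

The \emph{vertical exponents} $\lambda_1>\lambda_2>\cdots$ are the Lyapunov exponents of $a_t$ on $E$. A vector of exponent $\lambda$ grows like $2^{\lambda n}$ under $a^n$. An \emph{invariant subbundle} is a measurable subbundle of $E$ preserved almost everywhere by each $g\in G$. Since $a$ is conjugate to $a^{-1}$, its exponents are symmetric about $0$.

\begin{definition}
An invariant subbundle is \emph{neutral} if all its exponents vanish. The bundle $E$ is \emph{proximal irreducible} if it has no proper nonzero invariant subbundle and $\lambda_1$ is positive and simple. A number $\chi>0$ is \emph{admissible} if it is not an exponent and every nonzero invariant subbundle has an exponent larger than $\chi$. Given $\chi$, a pair $(x,x')$ is \emph{asymptotic} if $d(a^{-n}x,a^{-n}x')=O(2^{-\chi n})$ as $n\to+\infty$.
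\end{definition}

If there is no nonzero neutral subbundle, every small $\chi$ is admissible. If $E$ has rank $2$, it is neutral or proximal irreducible, because an invariant line has exponent $0$. Being asymptotic is an equivalence relation, invariant under the upper triangular group $P$.

For $s\in\R$ put
\[
S_s(x)=\Big\{w\in E_x:\ \limsup_{n\to\infty}\tfrac1n\log|D(a^nu_s)w|\le\chi\Big\}.
\]
Versions of the next lemma are well known, see e.g.\ \cite{CE}.

\begin{lemma}\label{lem:slow}
Let $\chi$ be admissible. For almost every $x$ and every $w\in E_x\setminus\{0\}$, the set $\{s:w\in S_s(x)\}$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
If $u_s$ is replaced by $g\in G$, the resulting subspace depends only on the coset $P^-g$, where $P^-$ is the lower triangular group. The cosets $P^-u_s$ fill the circle $P^-\backslash G$ except for one point. So the largest dimension $q$ of a subspace contained in $S_s(x)$ for a positive measure set of $s$ is $G$-invariant, hence almost surely constant. Suppose $q\geq1$.

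The sets $I_F=\{s:F\subset S_s(x)\}$, $\dim F=q$, are disjoint modulo null sets. Let $m(x)=\max_F\Leb(I_F\cap[0,1])$. Since $u_{s'}a^nu_s=a^nu_{s+2^{-n}s'}$, we have $m(a^nu_sx)\to1$ whenever $s$ is a density point of some $I_F$. By Fubini's theorem and ergodicity of $a$, $m=1$ almost everywhere.

Applying this to the points $u_{j/2}x$, $j\in\Z$, we see that one $I_F$ has full measure in $\R$. Thus $F(x)=\{w:w\in S_s(x)\text{ for a.e. }s\}$ is a nonzero invariant subbundle. Its exponents are at most $\chi$, a contradiction.
\end{proof}

\subsection{Fast unstable curves}\label{sec:W}

Let $E$ be proximal irreducible and fix $\chi\in(\max(\lambda_2,0),\lambda_1)$. This $\chi$ is admissible. Let $W(x)$ be the set of points asymptotic to $x$, let $E^1$ be the top Oseledets line, and let $e(x)\in E^1(x)$ be a measurable unit vector. We use three standard facts: the stable manifold theorem \cite{Ru}, applied in the fibres, affine parameters \cite{KK,BR}, and leafwise measures \cite{LY,EL}.

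\begin{itemize}
\item[\textbf{W1}.] For almost every $x$ there is a unique injective $C^1$ immersion $H_x:\R\to X$ with image $W(x)$ such that $H_x(0)=x$, $H_x'(0)=e(x)$ and $|Da^{-n}H_x'(\tau)|/|Da^{-n}e(x)|\to1$ for all $\tau$. It depends measurably on $x$. In these parameters, changes of base point are affine, and so are the elements of $P$, because $a^{-n}u_sa^n\to\id$.
\item[\textbf{W2}.] There is a measurable $\delta(x)>0$ with the following property. If a pair satisfies $d(a^{-n}x,a^{-n}x')\le\delta2^{-\chi n}$ for all $n\ge0$, where $\delta\le\delta(x)$, then $x'=H_x(\tau)$ with $|\tau|\le2\delta$ and $\frac12\le|H_x'(\tau)|\le2$.
\item[\textbf{W3}.] There are measurable partitions $\zeta_1,\zeta_2,\dots$ into bounded arcs of the curves $W$ such that, for almost every $x$, each compact arc of $W(x)$ lies in some $\zeta_n(x)$. If $\rho$ is a measure on $X\times Y$ with first marginal $\mu$, then for almost every $z=(x,y)$ there is a Radon measure $\cL_z$ on $\R$, unique up to a scalar and with $0$ in its support, whose image under $H_x$ gives the conditional measures of $\rho_y$ on all the $\zeta_n(x)$. On a conull set these \emph{leafwise measures} agree up to scalars under changes of base point.
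\end{itemize}

\begin{definition}
$X$ is \emph{exceptional} if $E$ is proximal irreducible and $E^1$ carries a measurable $U$-invariant norm $\|\cdot\|$. In that case a joining $\rho$ is a \emph{slide} of $\rho'$ if there is a $U$-invariant law of triples $(x,x',y)$ such that $(x,y)$ has law $\rho$, $(x',y)$ has law $\rho'$, and $x=H_{x'}(\tau)$ with $\|\tau e(x')\|$ constant, possibly zero.
\end{definition}

\subsection{Dyadic coding of horocycles}\label{sec:code}

Let $g_0=a$ and $g_1=u_1a$. Fix $M\geq1$ such that $g_0^{\pm1},g_1^{\pm1}$ are $2^M$-Lipschitz on $X$. For a $2$-adic integer $\omega=\sum\omega_j2^j\in\Z_2$, let $[\omega]_k=\sum_{j<k}\omega_j2^j$. The \emph{ancestors} of $(x,\omega)$ are
\begin{equation}\label{eq:anc}
x_k=a^{-k}u_{-[\omega]_k}x=u_{-2^{-k}[\omega]_k}a^{-k}x,\qquad\text{so that}\qquad x_0=x,\quad x_k=g_{\omega_k}x_{k+1}.
\end{equation}
The $2^k$ points $(u_jx,\omega+j)$ with $0\le[\omega]_k+j<2^k$ have the same $k$-th ancestor.

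\section{Divergence of nearby orbits}

In this section $X\to B$ is any $G$-bundle and $\chi$ is admissible. For $n\le\infty$ let $\Delta_n$ be the set of pairs with $d(a^{-j}x,a^{-j}x')\le2^{-\chi j}$ for all integers $0\le j\le n$.

The first proposition replaces polynomial divergence. It is a non-uniform analogue of the recurrence estimates for two-point motions in \cite{DK,BQ}.

\begin{proposition}\label{pro:pair}
For every $\eta>0$ there are $\cR\subset X$ with $\mu(\cR)>1-\eta$ and $C,c>0$ such that for every pair $(x,x')$, every $n\geq1$ and every $\delta>0$,
\[
\Leb\{s\in[0,2^n]:\ u_sx\in\cR,\ d(u_sx,u_sx')\le\delta,\ (u_sx,u_sx')\notin\Delta_n\}\le C\delta^c2^n.
\]
Consequently every $U$-invariant probability measure $\vartheta$ on pairs satisfies
\begin{equation}\label{eq:pair}
\vartheta\{x\in\cR,\ d(x,x')\le\delta,\ (x,x')\notin\Delta_\infty\}\le C\delta^c.
\end{equation}
\end{proposition}

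We need the following lemma. Fix $\chi<\chi_1<\chi_2$ with no exponent in $[\chi,\chi_2]$.

\begin{lemma}\label{lem:exp}
For every $\epsilon>0$ there are $L$ and a compact $\Omega\subset X$ with $\mu(\Omega)>1-\epsilon$ such that for all $x\in u_{[-1,0]}\Omega$ and $w\in E_x$, the inequality $|D(u_ia^L)w|\ge2^{\chi_1L+1}|w|$ holds for all but $\epsilon2^L$ of the integers $0\le i<2^L$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slow}, compactness of the unit sphere and Fatou's lemma, almost every $x$ satisfies
\[
\lim_{\beta\to0}\ \sup_{|w|=1}\Leb\{s\in[-1,1]:\operatorname{dist}(w,S_s(x))<\beta\}=0 .
\]
The Oseledets theorem at the points $u_sx$ then gives
\[
\lim_{L\to\infty}\ \sup_{|w|=1}\Leb\{s\in[-1,1]:|D(a^Lu_s)w|<2^{\chi_2L}\}=0 .
\]
Take $L$ large and $\Omega$ such that this supremum is below $\epsilon$ on $\Omega$. For $s,t\in[0,1]$ we have $u_ia^Lu_{-s}=u_{-t}a^Lu_{2^{-L}(i+t)-s}$. So each bad $i$ at $u_{-s}x$ produces its own interval of length $2^{-L}$ of bad parameters at $x$.
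\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:pair}]
Let $\theta=(\chi_1-\chi)/(2\chi_1+2M)$. Choose $\epsilon<\theta\eta$ with $\epsilon^\theta\le\frac14$, and take $L,\Omega$ from Lemma \ref{lem:exp}. Let $\cR$ be the set of $x$ such that, for every $i\ge1$, at most $\theta i$ of the points $a^{-L}x,\dots,a^{-iL}x$ lie outside $\Omega$. By the maximal ergodic inequality, $\mu(\cR)>1-\eta$.

We may assume that $\delta$ is small. Since the pair is arbitrary, it suffices to count integers $s$. Choose $s\in\{0,\dots,2^n-1\}$ uniformly. Let $x_j,x_j'$ be the ancestors of $(u_sx,s)$ and $(u_sx',s)$, and put $d_j=d(x_j,x_j')$. These depend only on the digits of $s$ in positions $\ge j$.

For a small constant $\delta_1$, call an index $1\le i\le n/L$ \emph{unlucky} if
\[
x_{iL}\in u_{[-1,0]}\Omega,\qquad d_{iL}\le\delta_1,\qquad d_{(i-1)L}<2^{\chi_1L}d_{iL}.
\]
By Lemma \ref{lem:exp} this has probability at most $\epsilon$, given the digits in positions $\ge iL$. So the probability that at least $\theta i$ of the first $i$ indices are unlucky is at most $2^i\epsilon^{\theta i}\le2^{-i}$. Let $i_0=\lfloor\log(1/\delta)/(2(\chi_1+M)L)\rfloor$. Outside an event of probability $2^{1-i_0}\le C\delta^c$, for every $i$ at most $\theta i+i_0$ of the first $i$ indices are unlucky.

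Assume this, and also $x_0\in\cR$ and $d_0\le\delta$. We always have $d_{iL}\le2^{ML}d_{(i-1)L}$. As long as $d_{iL}\le\delta_1$, we have $d_{iL}\le2^{-\chi_1L}d_{(i-1)L}$ for all but $2\theta i+i_0$ of the first $i$ indices. By induction,
\[
\log d_{iL}\le\log\delta-\chi_1Li+(\chi_1+M)L(2\theta i+i_0)\le\tfrac12\log\delta-\chi Li ,
\]
which also keeps $d_{(i+1)L}$ below $\delta_1$. By \eqref{eq:anc}, $(x_0,x_0')\in\Delta_n$.

To get \eqref{eq:pair}, integrate and let $n\to\infty$.
\end{proof}

The next proposition makes the contraction uniform over all ergodic measures on pairs.

\begin{proposition}\label{pro:unif}
For every $p>0$ there are $\delta_0>0$ and $\eta_n\to0$ with the following property. Let $\vartheta$ be an ergodic $U$-invariant measure on pairs, with first marginal $\mu$, such that $\vartheta\{d\le\delta_0\}\ge p$. Then almost every pair is asymptotic, and $\int d(a^{-n}x,a^{-n}x')\,d\vartheta\le\eta_n$ for all $n$.
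\end{proposition}

\begin{lemma}\label{lem:norm}
Let $U$ act linearly on a finite-dimensional measurable vector bundle $\cV$ over $(X,\mu)$. There is a $U$-invariant subbundle $\cV^b$, with a measurable $U$-invariant norm, that carries every $U$-invariant probability measure on $\cV$ projecting to $\mu$.
\end{lemma}

\begin{proof}
Choose such a measure $m$ for which the span $\cV^b_x$ of the support of the conditional measure $m_x$ has maximal dimension. Averaging $m$ with any other such measure shows that $\cV^b$ carries the latter.

Let $c(x)=\min m_x\{\ell\ne0\}$, the minimum being over nonzero linear forms $\ell$ on $\cV^b_x$. It is positive by lower semicontinuity. The set of forms with $\int\min(1,|\ell|)\,dm_x\le c(x)/2$ is a neighbourhood of $0$, is bounded by Fatou's lemma, and is $U$-equivariant. Let $\|w\|$ be the supremum of $|\ell(w)|$ over this set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:unif}]
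By \eqref{eq:pair} with $\eta=p/4$, we have $\vartheta(\Delta_\infty)\ge p/2$ if $\delta_0$ is small. By ergodicity almost every pair is asymptotic.

We linearize such pairs by jets, in the spirit of normal form theory (compare \cite{BEFR}). Put $\chi'=\chi/2$ and choose an integer $R$ with $R\chi'>\lambda_1+1$. Let $\cJ_x$ be the dual of the space of $R$-jets at $x$ of functions on the fibre that vanish at $x$. The group $G$ acts linearly on $\cJ$, and $E\subset\cJ$ is invariant. For $x'=\exp_xw$ close to $x$, let $j(x,x')\in\cJ_x$ send $\varphi$ to the value at $w$ of the Taylor polynomial of $\varphi\circ\exp_x$ of degree $R$. For $g$ in a compact set,
\begin{equation}\label{eq:jet}
j(x,x')=w+O(|w|^2),\qquad g\,j(x,x')=j(gx,gx')+O(|w|^{R+1}).
\end{equation}

Let $\cJ^\gamma$ consist of the vectors $\xi$ with $\limsup\frac1n\log|a^{-n}\xi|<-\gamma$. It is $P$-invariant. Fix $\gamma\in(\lambda_1,\lambda_1+1)$ which is not an exponent of $\cJ$, and let $\Pi$ be the Oseledets projection with kernel $\cJ^\gamma$. It is the identity on $E$. We identify its image with $\cV=\cJ/\cJ^\gamma$.

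For an asymptotic pair write $d_n=d(a^{-n}x,a^{-n}x')$ and $j_n=j(a^{-n}x,a^{-n}x')$. By \eqref{eq:jet} and the Oseledets theorem, the limit $\iota(x,x')=\lim a^n\Pi j_n$ exists, and
\begin{equation}\label{eq:shadow}
|\Pi j_n-a^{-n}\iota|\le b(x)\sum_{i\ge n}2^{\gamma i}d_i^{R+1}
\end{equation}
whenever the $d_i$, $i\geq n$, are smaller than a fixed constant. Here $b$ is a finite measurable function of $x$ alone. Three properties follow:
\begin{itemize}
\item $\iota$ lies in the sum of the Oseledets spaces with exponent larger than $\chi'$;
\item on $\Delta_\infty$, $|\iota|$ is bounded by a function of $x$;
\item as a map to $\cV$, $\iota$ is $U$-equivariant (apply \eqref{eq:jet} to $g=a^{-n}u_sa^n$).
\end{itemize}

By Lemma \ref{lem:norm} and ergodicity, $\|\iota\|$ is constant $\vartheta$-almost surely. Since $\vartheta(\Delta_\infty)\ge p/2$, this constant is bounded independently of $\vartheta$. Hence $|a^{-n}\iota|=o(2^{-\chi'n})$, at a rate that depends on $x$ but not on $x'$ or $\vartheta$.

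Suppose that $d_i\le2^{-\chi'i}$ for all $i>n$, as is the case for large $n$. Then $d_n\le2^{M}2^{-\chi'n}$. Since $\|\Pi\|$ grows subexponentially along the orbit, \eqref{eq:jet} and \eqref{eq:shadow} improve this to $d_n=o(2^{-\chi'n})$, again at a rate depending only on $x$. By downward induction, $d_n\le2^{-\chi'n}$ for all $n\ge n(x)$, where $n(x)$ does not depend on $\vartheta$. Take $\eta_n=2^{-\chi'n}+\operatorname{diam}(X)\,\mu\{n(x)>n\}$.
\end{proof}

\section{Disjointness criterion}

In this section $X\to B$ is a $G$-bundle, $\mu$ is a smooth volume, $E$ is proximal irreducible, and $\chi$ is as in Section \ref{sec:W}.

\begin{theorem}\label{thm:dis}
There is an intermediate $G$-factor $X\to\widehat B\to B$, finite-to-one over $B$, with the following property. Let $\rho$ be an ergodic joining of the horocycle flow on $X$ with any ergodic flow $(Y,T_t)$. Then either $\rho$ is finite over $B\times Y$, or $X$ and $Y$ are conditionally independent given $\widehat B$.
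\end{theorem}

For $X=G/\Gamma$ and $B$ a point this is Ratner's finite fibre theorem \cite{R83}. We replace $Y$ by $B\times Y$, so that $\rho$ is a joining over $B$. The theorem follows from two propositions.

\begin{proposition}\label{pro:drift}
If $\rho$ is not finite over $Y$, then $\cL_z$ is Lebesgue measure for almost every $z$.
\end{proposition}

Let $\cH\subset L^2(\mu)$ be the space of functions that are measurable with respect to every $\zeta_n$. Equivalently, they are constant along the curves $W$ outside a null set.

\begin{proposition}\label{pro:erg}
$\cH=L^2(\widehat B)$ for a $G$-factor $\widehat B$ that is finite-to-one over $B$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dis}]
Suppose that $\rho$ is not finite over $Y$. By Proposition \ref{pro:drift}, the law of $x$ given $\zeta_n(x)$ and $y$ does not depend on $y$. So for bounded $\varphi$, the conditional expectation of $\varphi(y)$ given $x$ is $\zeta_n$-measurable for every $n$. By Proposition \ref{pro:erg} it is a function on $\widehat B$.
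\end{proof}

\subsection{Proof of Proposition \ref{pro:drift}}

Let $\vartheta=\int\rho_y\otimes\rho_y\,d\nu(y)$. It is a $U$-invariant measure on pairs.

\begin{lemma}\label{lem:leaf}
$\vartheta$-almost no pair is asymptotic.
\end{lemma}

\begin{proof}
Otherwise $\rho_y(W(x))$ is a positive constant, by ergodicity, and $\rho_y$ is carried by finitely many curves. The smaller of the $\rho_y$-masses of the two components of $W(x)\setminus\{x\}$ is also constant. For a finite measure $m$ on $\R$, the restriction of $m$ to a level set of $\tau\mapsto m(-\infty,\tau)$ is carried by at most one point, and likewise for $m(\tau,\infty)$. So on each curve $\rho_y$ consists of at most two atoms, and $\rho$ is finite over $Y$.
\end{proof}

We work on the space of points $z=(x,y,\omega,h)\in X\times Y\times\Z_2\times[0,1)$, with the measure $\hat\rho=\rho\otimes\mathrm{Haar}\otimes\Leb$. For $j\le i$ let $A_{i,j}:E_{x_i}\to E_{x_j}$ be the derivative of $g_{\omega_j}\cdots g_{\omega_{i-1}}$, and let
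\[
\sigma_k(z)=\log|A_{k,0}\,e(x_k)| .
\]
Then $|\sigma_{k+1}-\sigma_k|\le M$ and $\sigma_k/k\to\lambda_1$ almost surely.

We first find pairs whose $k$-th ancestors are at a prescribed distance.

\begin{lemma}\label{lem:partner}
There are $p,\kappa>0$ such that the following holds for all integers $m,n\ge0$, with $\delta=2^{-m}$. For a set of $k$ of positive lower density there is a coupling $z=(x,y,\omega,h)$, $z'=(x',y,\omega,h)$ of $\hat\rho$ with itself such that $d(x,x')\le2^{-n}$ and, with probability at least $p$,
\begin{equation}\label{eq:crit}
\kappa\delta\le2^{\sigma_k(z)}d(x_k,x_k')\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
For $i\in\Z$ let $\cD_i$ be the Voronoi partition of a maximal $2^{-i-1}$-separated subset of $X$. Put $m_k=\lceil\sigma_k\rceil+m$ and $\xi_k(z)=(m_k,\cD_{m_k}(x_k))$.

\emph{The entropy of $\xi_k$ grows linearly.} Take $\cR,C,c$ from Proposition \ref{pro:pair} with $\eta=\frac14$. For large $k$ the event $\{x_k\in\cR,\ \sigma_k\ge\lambda_1k/2\}$ has probability at least $\frac23$. If $z''$ is a conditionally independent copy of $z$ given $(y,\omega)$, then $(x_k,x_k'')$ has law $a^{-k}\vartheta$. This law is $U$-invariant and gives no mass to $\Delta_\infty$, by Lemma \ref{lem:leaf}. By \eqref{eq:pair}, the probability that the event occurs and $\xi_k(z'')=\xi_k(z)$ is at most $C2^{-c\lambda_1k/2}$.

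By Markov's inequality, with probability at least $\frac12$ the atom of $\xi_k$ has conditional mass at most $2^{-c\lambda_1k/4}$. Let $\cF$ be generated by $y,\omega,h$ and $\cD_n(x)$, and put $c_1=c\lambda_1/8$. We obtain
\begin{equation}\label{eq:ent}
H(\xi_k\mid\cF)\ge c_1k-O_n(1).
\end{equation}

\emph{Entropy increments produce pairs.} Let $z'$ be a conditionally independent copy of $z$ given $\xi_k$ and $\cF$. For an integer $\ell\geq1$ let $p_k$ be the probability that $d(x_k,x'_k)>2^{-m_k-2M\ell}$. There is a constant $C_1$, depending only on the bundle, with two properties. Given $z$, the variable $\xi_{k+\ell}(z')$ takes at most $2^{C_1\ell}$ values. If moreover $d(x_k,x'_k)\le2^{-m_k-2M\ell}$, it takes at most $C_1\ell$ values. Indeed, there are at most $2M\ell+3$ choices of $m_{k+\ell}(z')$, and $x'_{k+\ell}$ is then within $2^{-m_k-M\ell}$ of $x_{k+\ell}$. Hence
\[
H(\xi_{k+\ell}\mid\xi_k,\cF)=H(\xi_{k+\ell}(z')\mid z)\le1+\log(C_1\ell)+p_kC_1\ell .
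\]
Fix $\ell$ with $1+\log(C_1\ell)\le c_1\ell/2$. Sum over multiples $k$ of $\ell$ and compare with \eqref{eq:ent}. The averages of $p_k$ have lower limit at least $c_1/(2C_1)$. The lemma follows with $p=c_1/(4C_1)$ and $\kappa=2^{-2M\ell-1}$.
\end{proof}

Next we select the times at which the derivative along $E^1$ is bounded. For $j\in\Z$ put
\[
h^j=h-\log|Du_j\,e(x)|,\qquad z^j=(u_jx,T_jy,\omega+j,h^j),
\]
and define the \emph{window}
\[
J_k(z)=\{j:\ 0\le[\omega]_k+j<2^k,\ h^j\in[0,1)\}.
\]
If $0\le[\omega]_k+j<2^k$, then $\sigma_k(z^j)+h^j=\sigma_k(z)+h$. The partially defined maps $z\mapsto z^j$ preserve $\hat\rho$. So the sets $\{z^j:j\in J_k(z)\}$ form a partition into finite classes with uniform conditional measures, and the classes increase with $k$.

\begin{lemma}\label{lem:window}
Fix $L$. Let $t_k(z)$ be the total variation distance between the uniform law on $\{0,1\}^L$ and the law of the word $(\omega_{k-L},\dots,\omega_{k-1})$ on the $k$-th class of $z$. Then $\int t_k\,d\hat\rho\to0$ along a set of $k$ of density one.
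\end{lemma}

\begin{proof}
Let $b_k=\int\log|J_k|\,d\hat\rho\le k$. Condition on the set of $2^k$ points $(u_jx,T_jy,\omega+j)$ with $0\le[\omega]_k+j<2^k$. The variable $\sigma_k+h$ then has density $2^{-k}|J_k|$ and lies in an interval of length $2Mk+1$. By Jensen's inequality, $b_k\ge k-\log(2Mk+1)$.

The proportion of the $k$-th class of $z$ having the same word as $z$ is $|J_{k-L}(z)|/|J_k(z)|$. So the mean entropy of the word on a class is $b_k-b_{k-L}\le L$. The deficits $L-b_k+b_{k-L}$ are nonnegative, and their sum over $k\le n$ is $O(\log n)$. Pinsker's inequality concludes the proof.
\end{proof}

For $0\le n\le k$ define a seminorm on $E_{x_k}$ by
\[
|w|_n=|A_{k,k-n}w|\,/\,|A_{k,k-n}e(x_k)| .
\]
The point $x_k$ has law $\mu$ and is independent of the digits $\omega_{k-1},\dots,\omega_0$. Continue these digits independently to a number $s=0.\omega_{k-1}\omega_{k-2}\dots$ in $[0,1]$. Then $A_{k,k-n}=D(u_{-\{2^ns\}}a^nu_s)$, which defines $|w|_n$ for all $n$. Since $\lambda_1$ is simple, $|\cdot|_n$ converges almost surely to the modulus of a linear form with kernel $S_s(x_k)$. By Lemma \ref{lem:slow} and compactness, for almost every value of $x_k$ the conditional probability that this limit is small at a unit vector $w$ is small, uniformly in $w$.

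Put $\epsilon=p/5000$. By the last paragraph and the theorems of Lusin and Oseledets, we can choose $C,\beta,L$ and compact sets $K_1\subset X$, $K\subset K_1\times Y$ as follows. On $K_1$, the field $e$ is continuous and $\delta(x)\geq1/C$. On $K$, the projective class of $\cL$ is continuous, and its transformation rules under changes of base point and under all $u_j\times T_j$ hold everywhere. Finally, for every $k\ge L$, the following hold with probability at least $1-10\epsilon$:
\begin{itemize}
\item[\textbf{G1}.] $(x,y)\in K$, $x_k\in K_1$ and $\epsilon\le h\le1-\epsilon$;
\item[\textbf{G2}.] $2^{-\sigma_i}\le C2^{-\chi i}$ and $\|A_{i,j}\|\le C2^{\sigma_i-\sigma_j+\chi i/2}$ for all $0\le j\le i$;
\item[\textbf{G3}.] $|w|_n\le C|w|$ for $n\le k$, and $\big||w|_k-|w|_L\big|\le\beta|w|$, for all $w\in E_{x_k}$;
\item[\textbf{G4}.] for each $w\in E_{x_k}$, at least $99\%$ of the $2^L$ possible words $(\omega_{k-L},\dots,\omega_{k-1})$ give $|w|_L\ge2\beta|w|$.
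\end{itemize}
Call such $z$ \emph{good}. Below, $C'$ and the implicit constants depend on these choices, but not on $k$ or $\delta$.

\begin{lemma}\label{lem:comp}
Let $\delta$ be small enough. Suppose that $z$ is good, and that $z'$ has the same coordinates $y,\omega$, with $x_k'\in K_1$ and $d(x_k,x_k')\le4\delta2^{-\sigma_k(z)}$. Then $x'_j=\exp_{x_j}w_j$ for $0\le j\le k$, where
\[
|w_j|\le C'\delta2^{-\chi j},\qquad|w_0-A_{k,0}w_k|\le C'\delta^2,\qquad|\sigma_k(z')-\sigma_k(z)|\le\epsilon/4 .
\]
\end{lemma}

\begin{proof}
We have $w_i=A_{i+1,i}w_{i+1}+O(|w_{i+1}|^2)$. Put $t_i=2^{\sigma_i}|w_i|$, with $\sigma_i=\sigma_i(z)$. By \textbf{G2},
\[
2^{\sigma_j}|w_j-A_{k,j}w_k|=O\Big(\sum_{i=j}^{k-1}2^{-\chi i/2}\,t_{i+1}^2\Big).
\]
By \textbf{G3}, $2^{\sigma_j}|A_{k,j}w_k|\le Ct_k$. Downward induction gives $t_j\le2Ct_k=O(\delta)$, and the first two claims follow.

In the exponential charts, let $e_j'$ be the image of $e(x_k')$ under the derivative along the points $x'_i$. Each step of this derivative is $A_{i+1,i}+O(|w_{i+1}|)$. As above,
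\[
2^{\sigma_j-\sigma_k}|e_j'-A_{k,j}e'_k|=O\Big(\delta\sum_{i=j}^{k-1}2^{-\chi i/2}\,2^{\sigma_{i+1}-\sigma_k}|e'_{i+1}|\Big).
\]
The same induction gives $2^{-\sigma_k}|e_0'|=|e_k'|_k+O(\delta)$. By uniform continuity of $e$ on $K_1$ and \textbf{G3}, $|e_k'|_k\to1$ uniformly as $\delta\to0$. This gives the third claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:drift}]
\emph{Step 1: a common good time.} Call $z$ \emph{very good} if it is good, $z^j$ is good for at least $99\%$ of $j\in J_k(z)$, and $t_k(z)\le\frac1{100}$. By Markov's inequality and Lemma \ref{lem:window}, this has probability at least $1-1011\epsilon$ for a set of $k$ of density one.

Fix a small $\delta=2^{-m}$ and any $n$. By Lemma \ref{lem:partner} there are $k\ge n$ and a coupling for which, with probability at least $p/2$, both $z$ and $z'$ are very good and \eqref{eq:crit} holds. Fix such $z,z'$ and write $x_k'=\exp_{x_k}w_k$.

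Lemma \ref{lem:comp} applies to $(z,z')$. If $j\in J_k(z)$ and $z^j$ is good, it also applies to $(z^j,z'^j)$, because the $k$-th ancestors are unchanged and $|\sigma_k(z^j)-\sigma_k(z)|\le1$. So the last coordinates of $z^j$ and $z'^j$ differ by at most $\epsilon/2$, and $j\in J_k(z')$ by \textbf{G1}. Symmetrically, every $j\in J_k(z')$ with $z'^j$ good lies in $J_k(z)$.

It follows that $z^j$ and $z'^j$ are both good for at least $97\%$ of $j\in J_k(z)$. By \textbf{G4} and the bound on $t_k(z)$, we can choose such a $j$ for which the word of $z^j$ gives $|w_k|_L\ge2\beta|w_k|$. By \textbf{G3} and \eqref{eq:crit}, the map $A_{k,0}$ of $z^j$ satisfies $|A_{k,0}w_k|\ge\beta\kappa\delta/2$. For small $\delta$, Lemma \ref{lem:comp} and \eqref{eq:anc} now give
\begin{equation}\label{eq:drift}
d(u_jx,u_jx')\ge\beta\kappa\delta/8,\qquad d(a^{-i}u_jx,a^{-i}u_jx')=O(\delta2^{-\chi i})\quad(0\le i\le k).
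\end{equation}
Moreover $(x,y)$, $(x',y)$ and their images under $u_j\times T_j$ lie in $K$, we have $d(x,x')\le2^{-n}$, and both $|Du_je(x)|$ and $|Du_je(x')|$ lie in $[\frac12,2]$.

\emph{Step 2: symmetries of the leafwise measures.} Take the upper limit of these sets of points $(x,y)$, first in $n$ and then in $m$. We get a set of $\rho$-measure at least $p/2$ on which, for arbitrarily small $\delta$, the configuration of Step 1 exists for infinitely many $n$. Let $z=(x,y)$ be in this set, and fix such a $\delta$.

Along a subsequence, the two image points converge to points $\tilde z=(\tilde x,\tilde y)$ and $\tilde z'=(\tilde x',\tilde y)$ of $K$. By \eqref{eq:drift} and \textbf{W2},
\[
H_{\tilde x'}(s)=H_{\tilde x}(\tau+bs),\qquad 0<|\tau|=O(\delta),\quad\tfrac12\le|b|\le2 .
\]
By equivariance and continuity on $K$, the measures $\cL_{\tilde z}$ and $\cL_{\tilde z'}$ are proportional to the images of $\cL_z$ under $s\mapsto\alpha s$ and $s\mapsto\alpha's$, with $|\alpha|,|\alpha'|\in[\frac12,2]$. So $s\mapsto(\tau+b\alpha's)/\alpha$ belongs to the closed group $\mathcal A_z$ of affine maps that preserve $\cL_z$ up to a scalar.

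As $\delta\to0$, a subsequence $f_i$ of these maps converges to some $f\in\mathcal A_z$ with $f(0)=0$. The maps $f_if^{-1}$ tend to the identity and do not fix $0$. Hence the identity component $\mathcal A_z^0$ does not fix $0$. This property is invariant under the flow, so it holds almost everywhere.

\emph{Step 3: identification of $\cL_z$.} Either $\mathcal A_z^0$ is the group of dilations about a point $s_0\neq0$, or it contains all translations.

In the first case $\cL_z$ has a nonzero density $\mathrm{const}\,|s-s_0|^\gamma$ on the half-line that contains $0$. Local finiteness forces $\gamma>-1$, so $\cL_z$ is infinite. But $z\mapsto(H_x(s_0),y)$ is constant on the sets $W(x)\times\{y\}$ and separates them. So, where this case occurs, these sets form a measurable partition, and $\cL_z$ is proportional to a conditional probability measure. Hence this case has measure zero.

In the second case $\cL_z=e^{\gamma s}ds$ up to a scalar. On the set where $\gamma\ne0$, the map $z\mapsto(H_x(1/\gamma),y)$ is a measurable bijection which translates each curve and multiplies its leafwise measure by $e^{-1}$. It therefore multiplies the restriction of $\rho$ to this set by $e^{-1}$. So the set is null, and $\gamma=0$ almost everywhere.
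\end{proof}

\subsection{Proof of Proposition \ref{pro:erg}}

The following lemma is a form, with measurable coefficients, of the localization principle of compensated compactness \cite{Ta}.

\begin{lemma}\label{lem:cc}
On a closed Riemannian manifold let $Z_1,Z_2,\dots$ be bounded measurable vector fields that span the tangent space almost everywhere, and let $\theta_1,\theta_2,\dots$ be bounded functions. Put $\mathcal K_i=\{f\in L^2:\dv(fZ_i)=f\theta_i\}$. If $(f_n)$ is bounded in $L^\infty$ and $\operatorname{dist}_{L^2}(f_n,\mathcal K_i)\to0$ for every $i$, then $(f_n)$ is relatively compact in $L^2$.
\end{lemma}

\begin{proof}
The spaces $\mathcal K_i$ are weakly closed. Passing to a subsequence and subtracting the weak limit, we may assume that $f_n\to0$ weakly. Let $\Lambda=(1-\Delta)^{-1/2}$, where $\Delta$ is the Laplacian. Since $\Lambda$ is compact and $\Lambda\dv$ is bounded on $L^2$, the hypothesis gives $\Lambda\dv(f_nZ_i)\to0$ in $L^2$.

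For a smooth field $Z$, the operator $f\mapsto\Lambda\dv(fZ)-\langle Z,\nabla\Lambda f\rangle$ is pseudodifferential of order $-1$, hence compact. For any bounded $Z$, its value at $f$ has $L^2$ norm $O(\|Z\|_4\|f\|_4)$, because $\nabla\Lambda$ is bounded on $L^4$. Approximating $Z_i$ in $L^4$ by smooth fields, we get $\langle Z_i,\nabla\Lambda f_n\rangle\to0$ in $L^2$ for each $i$.

Therefore $\nabla\Lambda f_n\to0$ in measure. Being bounded in $L^4$, it tends to $0$ in $L^2$. Finally $\|f_n\|_2^2=\|\Lambda f_n\|_2^2+\|\nabla\Lambda f_n\|_2^2\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:erg}]
The space $\cH$ is $L^2$ of a $P$-invariant $\sigma$-algebra containing that of $B$. Let $\cH^r=\{f\circ v_r:f\in\cH\}$. Since $\bigcup_{r\in\Q}Pv_r$ is dense in $G$, the space $\bigcap_{r\in\Q}\cH^r$ is $G$-invariant. Write it as $L^2(\widehat B)$. For the same reason, the span of the lines $Dv_{-r}E^1(v_rx)$, $r\in\Q$, is an invariant subbundle, so it equals $E$.

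All these function spaces are modules over $L^\infty(B)$. They decompose into subspaces of the spaces $L^2(\mu_b)$, where $\mu_b$ is the conditional volume on the fibre over $b$. This decomposition commutes with countable intersections.

Proposition \ref{pro:drift}, applied with $Y=B$, shows that the conditional measure of $\mu$ on an atom of $v_{-r}\zeta_n$ is $ds$, where $s\in[0,1]$ is an affine parameter. Let $\phi(s)=s(1-s)(1-2s)$. The field $Z=\phi(s)\partial_s$ and the function $\theta=\phi'(s)$ do not depend on the orientation. Set both equal to zero on the atoms where $\sup|\partial_s|>i$. Integration by parts on the atoms gives $\dv(fZ)=f\theta$ for $f\in\cH^r_b$, the divergence being taken with respect to $\mu_b$.

As $r,n,i$ vary, these countably many fields span $E$ almost everywhere. We apply Lemma \ref{lem:cc} with a metric whose volume is $\mu_b$. For almost every $b$ we obtain:
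\begin{itemize}
\item[$(*)$] a sequence bounded in $L^\infty(\mu_b)$, whose distance to $\cH_b^r$ tends to $0$ for each $r\in\Q$, is relatively compact in $L^2(\mu_b)$.
\end{itemize}
In particular the $\sigma$-algebra of $\widehat B$ is purely atomic on almost every fibre. By ergodicity the atoms have equal masses, so $\widehat B\to B$ is finite-to-one.

It remains to show that a bounded $f\in\cH$ orthogonal to $L^2(\widehat B)$ vanishes. The functions $f_n=f\circ a^n$ have the same properties, and
\[
\|f_n\circ v_r-f_n\|_2=\|f\circ v_{2^{-n}r}-f\|_2\to0,\qquad f_n\circ v_r\in\cH^r .
\]
So along a subsequence, $(*)$ applies to the restrictions of $f_n$ to almost every fibre. Their limit points lie in $\bigcap_r\cH_b^r$ and are orthogonal to it, so they are zero. By dominated convergence, $\|f\|_2=\|f_n\|_2\to0$ along this subsequence.
\end{proof}

\section{Joinings invariant under $\mathrm{SL}(2,\R)$}

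In this section $X\to B$ is any $G$-bundle, $Y$ is an ergodic $G$-space with a $G$-factor map onto $B$, and $\rho$ is an ergodic joining over $B$ of the horocycle flows. We treat two situations separately.

\subsection{Finite joinings}

The idea of renormalizing by $a_{-t}$ is Ratner's \cite{R86}.

\begin{theorem}\label{thm:fin}
Let $\chi$ be admissible and suppose that $\rho_y$ consists of $q<\infty$ atoms. Then, as $t\to+\infty$, the conditional measures of $a_{-t}\rho$ converge in measure to those of an ergodic $G$-invariant joining $\rho_\infty$, and these consist of at most $q$ atoms. Moreover there is an ergodic $U$-invariant law of triples $(x,x',y)$ such that $(x,y)$ has law $\rho$, $(x',y)$ has law $\rho_\infty$, and $(x,x')$ is asymptotic.
\end{theorem}

\begin{proof}
\emph{Step 1: convergence.} A \emph{coupling} of two joinings $\rho',\rho''$ over $B$ will mean a $U$-invariant law of triples $(x',x'',y)$ with these two projections. Let $\bar d(\rho',\rho'')$ be the infimum of $\int d(x',x'')$ over couplings. It satisfies the triangle inequality, and it dominates the mean Wasserstein distance between $\rho_y'$ and $\rho_y''$.

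Take $\delta_0,\eta_n$ from Proposition \ref{pro:unif} with $p=1/(2q)$. Call two ergodic joinings \emph{adjacent} if some coupling gives mass at least $p$ to $\{d\le\delta_0\}$. Passing to a component, this coupling can be taken ergodic. So adjacent joinings satisfy $\bar d(a^{-n}\rho',a^{-n}\rho'')\le\eta_n$. Conversely, $\bar d<\delta_0/2$ implies adjacency. Fix $n$ with $\eta_n<\delta_0/4$. If $\rho',\rho''$ are connected by a chain of $2\ell$ adjacencies, then $a^{-n}\rho',a^{-n}\rho''$ are connected by a chain of $\ell$.

The conditional measures of $a_{-t}\rho$ are $a_{-t}\rho_{a_ty}$. They are uniform on $q$ points and depend continuously on $t$, in measure. The conditionally independent coupling therefore shows that $a_{-t}\rho$ and $a_{-t'}\rho$ are adjacent when $t,t'$ are bounded and close enough. So there is $\ell$ such that $\rho$ is connected to $a_{-t}\rho$ by a chain of length $\ell$ for all $0\le t\le n\ln2$.

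If $\rho$ is connected to $a_{-t}\rho$ by a chain of length $2\ell$, then it is connected to $a^{-n}a_{-t}\rho$ by a chain of length $\ell+\ell$, through $a^{-n}\rho$. Hence length $2\ell$ suffices for all $t\ge0$, and
\[
\bar d(a^{-m}\rho,\,a^{-m}a_{-t}\rho)\le2\ell\eta_m\qquad(m\geq1,\ t\ge0).
\]
Thus the conditional measures of $a_{-t}\rho$ converge. The limit joining $\rho_\infty$ is invariant under $u_s$ and $a_t$, and has at most $q$ atoms over each $y$. Taking weak limits of couplings gives $\bar d(a^{-m}\rho,\rho_\infty)\le2\ell\eta_m$.

\emph{Step 2: $G$-invariance.} Let $\Psi(y)$ be the support of $(\rho_\infty)_y$, and put $\Psi_r(y)=v_{-r}\Psi(v_ry)$. The cardinality of $\Psi$ is constant, and $\Psi_r\to\Psi$ in measure as $r\to0$. Fix $|r|\le\frac12$. For $s\in[0,1]$ we have $u_sv_{-r}=v_{-r'}g$, where $r'=r/(1-sr)$ and $g$ is upper triangular with positive diagonal. Hence
\[
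a^nu_s\Psi_r(y)=\Psi_{2^{-n}r'}(a^nu_sy).
\]

Choose $(x,y)$ with law $\rho_\infty$ and $s\in[0,1]$ uniformly. Given $\eta$ and $\delta$, take $\cR$ from Proposition \ref{pro:pair}. Since $(a^nu_sx,a^nu_sy)$ has law $\rho_\infty$, with probability at least $1-\eta-o(1)$ the point $a^nu_sx$ lies in $\cR$ and is $\delta$-close to $a^nu_sx'$ for some $x'\in\Psi_r(y)$.

Apply Proposition \ref{pro:pair} to the at most $q$ pairs $(a^nx,a^nx')$. With probability at least $1-\eta-qC\delta^c-o(1)$, some $(a^nu_sx,a^nu_sx')$ lies in $\Delta_n$, and so $d(x,\Psi_r(y))=O(2^{-\chi n})$. Let $n\to\infty$, then $\delta\to0$, then $\eta\to0$. We get $\Psi\subset\Psi_r$, hence $\Psi=\Psi_r$.

So $\Psi$ is $G$-equivariant, and the uniform measures on the sets $\Psi(y)$ define a $G$-invariant measure. The density of $\rho_\infty$ with respect to it is $U$-invariant. By Moore's theorem $\rho_\infty$ is $G$-invariant.

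\emph{Step 3: the asymptotic coupling.} For large $m$, some coupling of $a^{-m}\rho$ and $\rho_\infty$ gives mass more than $\frac12$ to $\{d\le\delta_0\}$. The same holds for a positive proportion of its ergodic components. Almost every one of these couples $a^{-m}\rho$ with a $G$-invariant ergodic component $\rho'$ of $\rho_\infty$, and is carried by asymptotic pairs by Proposition \ref{pro:unif}. Its image under $a^m$ is an asymptotic coupling of $\rho$ and $\rho'$. Therefore $a^{-n}\rho\to\rho'$, and $\rho'=\rho_\infty$.
\end{proof}

\subsection{Neutral bundles}

The next proof combines Ratner's shearing argument \cite{R83} with the entropy argument behind the invariance principle \cite{L,AV}.

\begin{proposition}\label{pro:zero}
If $E$ is neutral, then $\rho$ is $G$-invariant.
\end{proposition}

\begin{proof}
Given $\epsilon,\eta>0$, there is a set $X_0$ of measure more than $1-\eta$ on which $\|Da^{i-j}|_{E_{a^{-i}x}}\|\le C2^{\epsilon\max(i,j)}$ for all $i,j\ge0$. Summing quadratic errors by induction on $|i-j|$, we obtain for large $n$, pairs with $x\in X_0$, and $0\le i,j\le n$:
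\begin{equation}\label{eq:zero}
d(a^{-i}x,a^{-i}x')\le2^{-4\epsilon n}\ \Longrightarrow\ d(a^{-j}x,a^{-j}x')\le2^{2\epsilon n}d(a^{-i}x,a^{-i}x').
\end{equation}

\emph{Invariance under $a_t$.} Fix $t>0$ and a continuous $\varphi$ on $X\times Y$. Put $D=\dim X$ and $\epsilon=1/(13D)$. Let $K\subset X_0\times Y$ be a compact set of points over $B$, with $\rho(K)\ge\frac12$, on which the ergodic averages of $\varphi$, $\varphi\circ a_t$ and $1_{X_0}$ converge uniformly.

Let $k$ be large. By Fubini's theorem there are $y$ and $2^{k-2}$ numbers $r\in[0,2^{-k}]$, mutually $2^{-2k}$-separated, for which $(x_r,v_ry)\in K$ for some $x_r$. The points $a^{-k}v_{-r}x_r$ lie in one fibre, and two of them are $O(2^{-k/D})$-close. This gives points $z=(x,y_1)$ and $z'=v_r(x',y_1)$ of $K$ with
\[
2^{-2k}\le r\le2^{-k},\qquad d(a^{-k}x,a^{-k}x')=O(2^{-k/D}).
\]
Apply \eqref{eq:zero} with $n=2k$ twice: at $x$ from level $k$ to level $2k$, and then at $u_sx$ from level $2k$ to level $0$. We get $d(u_sx,u_sx')\le2^{-4\epsilon k}$ for all $s\in[0,2^{2k}]$ with $u_sx\in X_0$.

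Now $u_{s'}v_r=v_{r'}a_\tau u_s$, where $e^{\tau/2}=1+s'r$, $s=s'/(1+s'r)$ and $r'=r/(1+s'r)$. Let $s'$ range over $[T,(1+\eta)T]$ with $T=(e^{t/2}-1)/r$. Then $s\le2^{2k}$, $\tau=t+O(\eta)$, and $ds/ds'$ is constant up to a factor $1+O(\eta)$. For all but a proportion $O(\eta)$ of these $s'$, the point $u_{s'}z'$ is close to $a_tu_sz$. Average $\varphi$, and let $k\to\infty$ and then $\eta\to0$. We get $\int\varphi\,d\rho=\int\varphi\circ a_t\,d\rho$.

\emph{Invariance under $v_r$.} Let $r=0.r_1r_2\dots$ be uniform in $[0,1)$ and, given $r$, let $(x,y)$ have law $v_{-r}\rho$. Put $(x^i,y^i)=v_{-\{2^ir\}}a^{-i}v_r(x,y)$. It is the image of $(x,y)$ under $v_{\lfloor2^ir\rfloor}a^{-i}$, which depends only on $r_1,\dots,r_i$. Since $\rho$ is $a$-invariant, $(x^i,y^i,\{2^ir\})$ has the same law as $(x,y,r)$ and is independent of $r_1,\dots,r_i$.

Let $Q$ be a finite partition of $X$ with null boundary, and let $\cD$ be a partition into $2^{O(\epsilon n)}$ sets of diameter at most $2^{-5\epsilon n}$. Write $\cF_i=(y,r_1,\dots,r_i)$. For $i<n$, the mutual information $I=I(r_1;Q(x)\mid y)$ satisfies
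\[
I=I(r_{i+1};Q(x^i)\mid\cF_i)\le I(r_{i+1};\cD(x)\mid\cF_i)+H(Q(x^i)\mid\cD(x),\cF_i).
\]
By \eqref{eq:zero} at $v_rx$, the last term tends to $0$ as $n\to\infty$, uniformly in $i$. Summing over $i$ gives $nI\le H(\cD)+o(n)=O(\epsilon n)$. As $\epsilon$ is arbitrary, $I=0$.

Since $Q$ is arbitrary and $y$ is independent of $r$, the digit $r_1$ is independent of $(x,y)$. By stationarity, $r_{i+1}$ is independent of $(x,y,r_1,\dots,r_i)$ for every $i$. So $r$ is independent of $(x,y)$. That is, $v_{-r}\rho$ is the same for almost every $r\in[0,1)$, and $\rho$ is invariant under every $v_r$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:iso}}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Apply Theorem \ref{thm:fin} to the graph of $\psi$, with $B$ a point, $q=1$ and $\chi$ small. If $\psi$ is invertible and $Y$ satisfies the same assumptions, apply it also to $\psi^{-1}$. The limit joining is then a graph over both coordinates.
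\end{proof}

\begin{lemma}\label{lem:half}
If $N$ is a surface and $X$ is exceptional, then $\lambda_1=\frac12$.
\end{lemma}

\begin{proof}
Let $\pm\hat e(x)\in E^1(x)$ be the unit vectors of the invariant norm. By ergodicity this norm is unique up to a constant, so $a_t$ multiplies it by a constant. By recurrence the constant is $e^{\lambda_1t}$.

For $g\in G$ with bottom row $\mathbf v$, put $e_{\mathbf v}(x)=Dg^{-1}\hat e(gx)$. Up to sign this depends only on $\mathbf v$, and it satisfies $e_{\mathbf v}(g'x)=Dg'e_{\mathbf vg'}(x)$ and $e_{c\mathbf v}=c^{2\lambda_1}e_{\mathbf v}$ for $c>0$.

For independent $\mathbf v,\mathbf v'$, the area $|e_{\mathbf v}\wedge e_{\mathbf v'}|$ is a function of $x$ invariant under a conjugate of $\{a_t\}$, hence constant. By equivariance and homogeneity it equals $c_0|\det(\mathbf v,\mathbf v')|^{2\lambda_1}$. Here $c_0>0$, since $e_{(0,1)}$ is unstable and $e_{(1,0)}$ is stable.

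Take $\mathbf v=(1,i)$ for $i=0,1,2,3$. The Pl\"ucker relation between four vectors in a plane gives $1+3^{2\lambda_1}=4^{2\lambda_1}$. Hence $2\lambda_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B=G/\Gamma$ and let $\rho^B$ be the projection of $\rho$ to $B\times Y$. By \cite{R83}, $\rho^B$ is the product or is finite over $Y$. In the second case, apply Theorem \ref{thm:fin} to $B$ over a point; its tangent bundle is irreducible by the Borel density theorem. Asymptotic points of $B$ lie on one $U$-orbit, and by ergodicity of the coupling they differ by a constant time. So in both cases $(u_c\times\id)\rho^B$ is $G$-invariant for some $c$.

Replace $\rho$ by $(u_c\times\id)\rho$. This does not change the limit of $a_{-t}\rho$. Then $Y'=(B\times Y,\rho^B)$ is an ergodic $G$-space, and $\rho$ is a joining of $X$ and $Y'$ over $B$. By Theorem \ref{thm:dis}, one of three cases occurs.

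\emph{$E$ is neutral.} Then $\rho$ is $G$-invariant by Proposition \ref{pro:zero}.

\emph{$X$ and $Y'$ are conditionally independent given $\widehat B$.} Since $\widehat B\to B$ is finite-to-one, the projection of $\rho$ to $\widehat B\times Y'$ has a bounded $U$-invariant density with respect to the relative product over $B$. By Moore's theorem this projection is $G$-invariant, and hence so is $\rho$.

\emph{$E$ is proximal irreducible and $\rho$ is finite over $Y'$.} Apply Theorem \ref{thm:fin} with $\chi$ as in Section \ref{sec:W}. It gives $\rho_\infty$ and an ergodic coupling with $x=H_{x'}(\tau)$. The law of $\tau e(x')$ is a $U$-invariant measure on $E^1$. If $\tau=0$ almost surely, then $\rho=\rho_\infty$. Otherwise $X$ is exceptional by Lemma \ref{lem:norm}, and $\|\tau e(x')\|$ is constant by ergodicity.

Together with Lemma \ref{lem:half}, this proves (1) and (2). In the first two cases $\rho=\rho_\infty$. In the third, $\rho_\infty$ is finite over $Y'$, so it is not the product. This proves (3).

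Finally, suppose that $\rho$ is a graph over $Y$. Then so is $\rho_\infty$: this is clear in the first two cases, and in the third it is the case $q=1$ of Theorem \ref{thm:fin}. Exchanging the roles of $X$ and $Y$ proves (4).
\end{proof}

\begin{remark}
Since $Y$ is arbitrary, Theorem \ref{thm:main} can be iterated. If $X_1,\dots,X_n$ are non-exceptional suspensions as in the theorem, then every ergodic joining of their $n$ horocycle flows is the image of a $G$-invariant joining under some $u_{c_1}\times\dots\times u_{c_n}$.
\end{remark}

Our methods leave two questions open.
\begin{itemize}
\item \textbf{Question 1:} Do Theorem \ref{thm:iso} and parts (1) and (3) of Theorem \ref{thm:main} hold for all ergodic smooth actions on closed manifolds? The missing cases include reducible cocycles, a multiple top exponent, and a neutral subbundle coexisting with nonzero vertical exponents.
\item \textbf{Question 2:} Can smoothness be replaced by the assumption that the flow $a_t$ has finite entropy?
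\end{itemize}

\end{document}
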